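# Instantaneous loss of all Sobolev regularity from small $H^2$ data for the stable IPM equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchini, Córdoba and Martínez-Zoroa found small $H^2$ perturbations of the stable profile $-x_2$ for which the solution of the incompressible porous media equation leaves $H^2$ but stays in every $H^s$, $s<2$. We show that all regularity can be lost. There are compactly supported $C^1$ data, smooth away from one point and arbitrarily small in $H^2$, for which no weak solution obeying the energy inequality lies in $L^1(0,T;H^s_{\rm loc})$ for any $s>0$, $T>0$. Non-existence in $L^1(0,T;H^s)$ is generic in $H^2$. The construction works for every smooth stratification and in the critical Besov spaces $B^{1+2/p}_{p,q}$, $q>1$.

## 1. Introduction

The incompressible porous media (IPM) equation on $\mathbb R^2$ is
$$\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla \pi-\rho e_2,\qquad \operatorname{div}u=0.$$
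Fix a smooth profile $\bar\rho(x_2)$ whose derivatives of order $\ge1$ are bounded. The main example is $\bar\rho=-x_2$. The perturbation $\theta=\rho-\bar\rho$ solves
$$\partial_t\theta+u[\theta]\cdot\nabla(\bar\rho+\theta)=0,\qquad \widehat{u[\theta]}(\xi)=\frac{\xi_1(\xi_2,-\xi_1)}{|\xi|^2}\,\hat\theta(\xi).\tag{1}$$
A *smooth solution* is one in $C([0,T];H^m)$ for all $m$. We use the standard local theory: smooth solutions exist for a short time, are unique, and continue while their $H^3$ norm is bounded.

### Known results

Bianchini, Córdoba and Martínez-Zoroa [1] constructed, for $\bar\rho=-x_2$, arbitrarily small $H^2$ data whose solution is outside $H^2$ for all small $t>0$. That solution stays in $C^1$ and in $H^s$ for every $s<2$. To my knowledge this is the strongest previous ill-posedness result for $H^2$ data.

In the other direction, Bianchini, Crin-Barat, Shou and Wang [2] proved global stability of the linear stable profile for data small in $H^s$, $s>2$. They also treat data in $\dot B^1_{2,1}\cap\dot B^2_{2,1}$ that are small in $\dot B^2_{2,1}$. See also [3, 4].

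Related negative results are the following.

- Kiselev and Yao [5] proved infinite-time growth from perturbations small in $H^{2-}$ in a strip. Xie and Yu [6] proved mild ill-posedness in $W^{1,\infty}$. The paper [3] cites a manuscript of its authors on instability in supercritical spaces, which I have not seen.
- Zheng [7] and Dai [8], following the forced constructions [9, 10], proved finite-time blow-up from smooth data on $\mathbb T^2$. Zheng's solution converges at the blow-up time in every $C^\alpha$, $\alpha<1$.
- Instantaneous loss of a positive amount of regularity is known for 2D Euler and SQG from supercritical data [11, 12, 13].

### New results

We use a wide solution class, modelled on Lions' dissipative solutions [14].

**Definition.** A function $\theta\in L^\infty(0,T;L^2)$ is an *admissible solution* with datum $\theta_{\rm in}\in L^2$ if, for every smooth solution $\tilde\theta$ and almost every $t$ at which both are defined,
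$$\|\theta(t)-\tilde\theta(t)\|_{L^2}\le\|\theta_{\rm in}-\tilde\theta(0)\|_{L^2}\exp\int_0^t\|\nabla(\bar\rho+\tilde\theta)\|_{L^\infty}.\tag{2}$$

We check in Section 6 that the following are admissible. Weak solutions are understood to lie in $L^\infty_tL^2$.

- **(A1)** Weak solutions obeying the energy inequality $\|\theta(t)\|_{L^2}^2+2\int_0^t\!\int\bar\rho'u_2\theta\le\|\theta_{\rm in}\|_{L^2}^2$.
- **(A2)** All weak solutions in $L^3(0,T;H^s)$ with $s>2/3$.
- **(A3)** Weak-$*$ limits of vanishing-diffusivity approximations. These exist globally for every $L^2$ datum.

For $0<s<1$ put
$$[f]_{s,\Omega}=\iint_{\Omega\times\Omega}\frac{|f(x)-f(x')|}{|x-x'|^{2+s}}\,dx\,dx'.$$
On a ball this is controlled by the $W^{s',p}$ norm for any $s'>s$ and $1\le p\le\infty$. We write $B_r=B(0,r)$. Recall that $B^3_{1,q}\subset B^{1+2/p}_{p,q}$ for all $p\ge1$, and that $H^2=B^2_{2,2}$.

**Theorem 1 (total loss of regularity).**

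(a) *Let $\varepsilon>0$ and $q>1$. There is $\theta_{\rm in}\in C^1_c(B_\varepsilon)\cap C^\infty(\mathbb R^2\setminus\{0\})$ with $\|\theta_{\rm in}\|_{H^2}+\|\theta_{\rm in}\|_{B^3_{1,q}}<\varepsilon$ such that every admissible solution with this datum, on any interval $[0,T]$, satisfies*
$$\int_0^T[\theta(t)]_{s,B_r}\,dt=\infty\qquad\text{for all }s\in(0,1),\ r>0.$$
*In particular, there is no weak solution at all in $L^\infty(0,T;H^s)$ with $s>2/3$.*

(b) *For all data in a dense $G_\delta$ subset of $H^2(\mathbb R^2)$, no admissible solution belongs to $L^1(0,T;W^{s,p}(\mathbb R^2))$ for any $T>0$, $s>0$, $1\le p\le\infty$.*

Below, "even" means even in the first variable.

**Theorem 2 (norm inflation in every positive regularity).** *Let $s\in(0,1)$, $q>1$, $\varepsilon>0$, and let $\theta_*\in C_c^\infty$ be even, for instance $\theta_*=0$. There are an even $\psi\in C_c^\infty(B_\varepsilon)$, a time $T<\varepsilon$, and a smooth solution $\theta$ on $[0,T]$ with datum $\theta_*+\psi$, such that*
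$$\|\psi\|_{H^2}+\|\psi\|_{B^3_{1,q}}<\varepsilon,\qquad\int_0^T[\theta(t)]_{s,B_\varepsilon}\,dt>\frac1\varepsilon .$$
*Moreover, with an absolute constant $C$,*
$$\|\psi\|_{C^1}\le C|\nabla(\bar\rho+\theta_*)(0)|+\varepsilon,\qquad|\nabla(\bar\rho+\theta_*+\psi)(0)|\le\varepsilon.\tag{3}$$

Thus the loss of the endpoint in [1] becomes a loss of two full derivatives. The ranges are optimal. By (2) with $\tilde\theta=0$, the $L^2$ norm stays bounded. By [2], for $\bar\rho=-x_2$ one cannot take $q=1$, nor replace $H^2$ by $H^s$ with $s>2$. Unlike the conclusion of [1], ours is integrated in time and concerns all admissible solutions. We make no uniqueness claim.

### Method

As in [1], we first make the density constant near the origin. In this hole we place $k$ nested layers that generate a strain, following [15, 16, 1]. The strain flattens one more layer, which becomes strongly Rayleigh–Taylor unstable and amplifies a tiny oscillation of frequency $N$. Amplification by an unstable layer also drives [7, 9, 10], and [7] uses Gevrey two-scale expansions.

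Three further ingredients give the total loss.

1. Flattened layers obey Gevrey estimates that are uniform in the flattening (Section 2).
2. The oscillation can be followed to amplitude $N^{-c}$ with $c$ arbitrarily small (Section 3). For this we make the phase an unknown, an idea from nonlinear geometric optics [17, 18].
3. A suitable layer shape makes the flattening exceed any prescribed power of $k$ (Sections 4 and 5).

## 2. Estimates uniform in the flattening

Fix $s\in(0,1)$ and set
$$\delta=s/300,\qquad\gamma=1-\delta.$$
Constants may depend on $s$. We write $a^\perp=(a_2,-a_1)$ and $\nabla^\perp=(\partial_2,-\partial_1)$.

We use functions of $(y,\vartheta)\in\mathbb R^2\times\mathbb T$, with normalized measure on $\mathbb T=\mathbb R/2\pi\mathbb Z$. Functions of $y$ alone are a special case, and $\nabla=\nabla_y$. The dual variable is $\zeta\in\mathbb R^2\times\mathbb Z$. Put $\langle\zeta\rangle=1+|\zeta|$, $w_\sigma=e^{\sigma|\zeta|^\gamma}$, and
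$$|F|_{\sigma,\mu}=\|\langle\zeta\rangle^\mu w_\sigma\hat F\|_{L^2},\qquad|F|_\sigma=|F|_{\sigma,0}.$$
The inner product of $|\cdot|_\sigma$ is $(\cdot,\cdot)_\sigma$. We also use the weights
$$\omega=w_\sigma\,(1+\nu|\zeta|^{1/2}),\quad0\le\nu\le\sigma,\qquad|F|_\omega=\|\omega\hat F\|_{L^2}.$$
Weights are identified with Fourier multipliers.

We call $F$ *Gevrey* if it has compact support and $|\partial^\alpha F|\le C^{|\alpha|+1}(\alpha!)^{1+\delta}$. Since $1/(1+\delta)>\gamma$, all the norms above are then finite, with bounds depending only on their indices, on $C$ and on the support.

The following estimates are of a standard type; compare [19].

**Lemma 3.** *Let $0<\sigma\le4$, and let $v(y)$ be real and divergence free.*

(a) $|FG|_\omega\le C\sigma^{-3}|F|_\omega|G|_\omega$ *and* $\|\partial^\alpha F\|_{L^\infty}\le C_\alpha\sigma^{-3-2|\alpha|}|F|_\sigma$.

(b) *If $\partial,\partial'$ are derivatives of order at most one, then*
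$$|\partial F\,\partial'G|_{\sigma,-1/2}\le C\sigma^{-6}\big(|F|_{\sigma,1/2}|G|_\sigma+|F|_\sigma|G|_{\sigma,1/2}\big).$$

(c) *If $\sigma\le1/2$, then* $\|\omega(GF)-G\,\omega F\|_{L^2}\le C\sigma|G|_1|F|_\omega$.

(d) $|(v\cdot\nabla F,F)_\sigma|\le C\sigma|v|_{\sigma+1/2}|F|_{\sigma,\gamma/2}^2$.

(e) *If $\sigma\ge1$, then*
$$|(v\cdot\nabla F,F)_\sigma|\le C|v|_{\sigma,-1/2}|F|^2_{\sigma,\gamma/2}+C|v|_{\sigma,-1/4}|F|_\sigma|F|_{\sigma,1/4}.$$

*Proof.* Write $w=w_\sigma$ and $\zeta=\zeta'+\zeta''$. The inequality $(1+x)^\gamma\le1+\gamma x^\gamma$ on $[0,1]$ and Cauchy–Schwarz give, for $\mu\ge0$,
$$w(\zeta)\le w(\zeta')w(\zeta'')^\gamma\ \text{ if }|\zeta''|\le|\zeta'|,\qquad\|\langle\zeta\rangle^\mu w^\gamma\hat F\|_{L^1}\le C_\mu\sigma^{-3-2\mu}|F|_\sigma.\tag{4}$$
Split each convolution according to which frequency is larger. Then (4) and Young's inequality give (a). They also give (b), because $\langle\zeta\rangle^{-1/2}\langle\zeta'\rangle\langle\zeta''\rangle\le\langle\zeta'\rangle^{1/2}\langle\zeta''\rangle^{3/2}$.

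The weight $\omega$ is symmetric and submultiplicative. Hence
$$|\omega(\zeta)-\omega(\zeta')|\le\omega(\zeta')(\omega(\zeta'')-1)\le C\sigma\,\omega(\zeta')\langle\zeta''\rangle w(\zeta''),$$
which gives (c).

Finally, $(v\cdot\nabla F,F)_\sigma=([w,v]\cdot\nabla F,wF)_{L^2}$. Let $\zeta''$ be the frequency of $v$. Since $|x^\gamma-1|\le|x-1|$,
$$|w(\zeta)-w(\zeta')|\,|\zeta'|\le\sigma|\zeta''||\zeta'|^\gamma\max(w(\zeta),w(\zeta')).$$
Together with $|\zeta'|^\gamma\le(\langle\zeta\rangle\langle\zeta'\rangle\langle\zeta''\rangle)^{\gamma/2}$, this gives (d). With (4), it also bounds the region $|\zeta''|\le|\zeta'|$ by the first term of (e). In the other region the left side is at most $|\zeta'|w(\zeta')^\gamma w(\zeta'')$. Inserting $1\le\langle\zeta''\rangle^{-1/4}\langle\zeta\rangle^{1/4}\langle\zeta'\rangle^{1/4}$ gives the second term. ∎

For $D\ge1/2$ let $M=\operatorname{diag}(D,D^{-1})$. If $\rho(x)=\eta\ell f(y)$ with $x=z+\ell My$, then $u[\rho](x)=\eta\ell M\,v_D[f](y)$, where $v_D$ has symbol
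$$m_D(\xi)=\frac{D\,\xi_1(\xi_2,-\xi_1)}{\xi_1^2+D^4\xi_2^2},\qquad|m_{D,1}|\le1,\quad|m_{D,2}|\le D.\tag{5}$$
The norm of $v_D$ on $L^2$ grows like $D$. On localized functions, however, it has order $1/2$ uniformly in $D$.

**Lemma 4.** *Let $\chi_1(y_2)$ be a Gevrey function of one variable. For $D\ge1/2$, $0<\sigma\le4$ and $0\le\mu\le1$,*
$$|v_D[\chi_1f]|_{\sigma,\mu-1/2}\le C(\chi_1)|f|_{\sigma,\mu}.$$

*Proof.* The weight $\tilde w=\langle\xi\rangle^\mu w_\sigma$ is submultiplicative, and multiplication by $\chi_1$ is a convolution in $\xi_2$. So for each $\xi_1$, both the $L^2_{\xi_2}$ and the $L^\infty_{\xi_2}$ norm of $\tilde w\,\widehat{\chi_1f}$ are at most $C\|\tilde w\hat f\|_{L^2_{\xi_2}}$. The first bound handles $m_{D,1}$. The second handles $m_{D,2}$, because
$$\int_{\mathbb R}m_{D,2}^2\,d\xi_2=\frac\pi2|\xi_1|.\qquad∎$$

Consider the model equation
$$\partial_\tau f+\big(v_{D(\tau)}[f]+E\big)\cdot\nabla f=0,\qquad0\le\tau\le\tau_1,\tag{6}$$
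under the assumptions
$$D\ge\tfrac12\text{ is continuous},\qquad E\in C_\tau L^2,\qquad\operatorname{div}E=0,\qquad|E(\tau)|_5\le C_0.\tag{7}$$
For each fixed $D$ and $E$, it has the same local theory as (1).

**Lemma 5.** *Let $f^{\rm in}$ be Gevrey. There are $\tau_0,C>0$, depending on $f^{\rm in}$ and $C_0$ but not on $D$, with the following property. If $\tau_1\le\tau_0$, the smooth solution of (6) with datum $f^{\rm in}$ exists on $[0,\tau_1]$, and*
$$|f|_3+|v_D[f]+E|_{5/2}\le C,\qquad\|f(\tau)-f^{\rm in}\|_{C^1}\le C\tau .$$

*Proof.* Take a Gevrey $\chi_1(y_2)$ equal to $1$ on the unit neighbourhood of $\operatorname{supp}f^{\rm in}$. First replace $v_D[f]$ by $v_D[\chi_1f]$ in (6). Let $\sigma=4-\Lambda\tau\in[3,4]$. Lemma 3(d), (e) and Lemma 4, with $\gamma/2\ge1/4$, give
$$\tfrac12\tfrac d{d\tau}|f|_\sigma^2+\Lambda\big(|f|_{\sigma,\gamma/2}^2-|f|_\sigma^2\big)\le C(1+|f|_\sigma)|f|_{\sigma,\gamma/2}^2 .$$
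Choose $\Lambda=C(1+2|f^{\rm in}|_4)$. Then $|f|_\sigma\le2|f^{\rm in}|_4$ for $\tau\le1/(2\Lambda)$.

The same estimate holds for the Fourier-truncated equations. Their limit is a solution obeying this bound. By Lemma 4 its velocity is bounded as claimed. For small $\tau_0$ its support therefore stays where $\chi_1=1$, so it solves (6). The $C^1$ estimate follows from the equation. ∎

## 3. Growth of an oscillation to large amplitude

Fix an even Gevrey $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let
$$g(y)=\chi(y_1)\int_{-\infty}^{y_2}\big(\chi(t)-\chi(t-4)\big)dt.$$
Then $g$ is Gevrey, $|\partial_2g|\le1$, and $\nabla g=e_2$ on $[-1,1]^2$. For a large integer $k$ set
$$N=e^{k^3},\qquad h=N^{-\delta},\qquad a=N^{-4}h^{21},\qquad g_N=g+a\,\chi(y_1)\chi(y_2)\cos(Ny_1).$$
The functions $g_N$ are bounded in $C^4$ and supported in $[-6,6]^2$.

**Proposition 6.** *Assume (7), with $E_1$ odd and $E_2$ even in $y_1$. Put $I(\tau)=\int_0^\tau D$, and suppose*
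$$\tau_1\le k^{-1/2},\qquad D\le e^k,\qquad I(\tau_1)\le4\log N.$$
*If $k\ge k_0(s,C_0)$, the smooth solution $f$ of (6) with datum $g_N$ exists on $[0,\tau_1]$. It satisfies $\|f\|_{H^3}\le N^C$ and $\|v_D[f]+E\|_{L^\infty}\le C$, and*
$$[f(\tau)]_{s,B_1}\ge N^{s/2}\qquad\text{whenever }I(\tau)\ge4\log N-1.$$

*Proof.* All $o(1)$ terms refer to $k\to\infty$ and are uniform in $D,E,\tau$. We write $X\lesssim Y$ for $X\le N^{o(1)}Y$; in particular $D\lesssim1$. A quantity is *negligible* if it is $O(e^{-cNh^3})$ for some $c>0$.

Let $P$ be the Fourier projection onto $|\zeta|\le Nh$. Since $h(Nh)^\gamma\ge Nh^3$,
$$|F|_{h/2}\le N^C\quad\Longrightarrow\quad(1-P)F\text{ is negligible in each fixed }H^m.\tag{8}$$

**Step 1. The background.** Let $\bar f$ solve (6) with datum $g$, and put $\bar v=v_D[\bar f]+E$. Let $\bar\varphi$ be transported by $\bar v$ with $\bar\varphi(0)=y_1$, and put $\bar n=\nabla\bar\varphi$.

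We have $(\partial_\tau+\bar v\cdot\nabla)(\bar\varphi-y_1)=-\bar v_1$. Lemma 3(d), with a radius decreasing linearly from $2$, gives $|\bar\varphi-y_1|_{3/2}\le C\tau$. Together with Lemma 5,
$$|\bar f|_3+|\bar v|_{5/2}\le C,\qquad|\bar n-e_1|_1+\|\bar f-g\|_{C^1}=o(1).\tag{9}$$
By symmetry, $\bar v_1$ and $\bar\varphi$ are odd in $y_1$. Hence the axis $y_1=0$ is invariant under $\bar v$, and $\bar n_2=0$ on it.

**Step 2. Darcy's law for profiles.** We look for an approximate solution $\bar f+\Theta^\sharp$, where
$$F^\sharp(y)=F(y,N\varphi(y)),\qquad\varphi=\bar\varphi+\phi,\qquad n=\nabla\varphi.$$
The unknowns are $\Theta(\tau,y,\vartheta)$ and $\phi(\tau,y)$. Write $\Theta=\Theta^0+\Theta^*$, where $\Theta^0$ is the $\vartheta$-mean.

Let $\mathsf A(n)$ be the matrix with columns $n^\perp$ and $M^{-2}n$. On $\mathbb R^2$-valued profiles of zero $\vartheta$-mean, define $\mathcal T$ by
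$$\mathsf A(n)=\begin{pmatrix}n_2&D^{-2}n_1\\-n_1&D^2n_2\end{pmatrix},\qquad\mathcal T=\mathsf A(n)+N^{-1}\mathsf A(\nabla)P\partial_\vartheta^{-1}.$$

Suppose $\sigma\in[h,2h]$ and $|\nabla\phi|_\omega\le2h^{10}$. By Lemma 3(a), (c) and (9), multiplication by $n-e_1$ has norm $o(1)$ for $|\cdot|_\omega$. The operator $N^{-1}\nabla P\partial_\vartheta^{-1}$ has norm at most $h$. The same estimates give
$$\|\omega\mathcal T\omega^{-1}-\mathsf A(\bar n)\|_{L^2\to L^2}\lesssim h.$$
Also $\|\mathsf A(\bar n)^{-1}\|_{L^\infty}\lesssim1$, since $\det\mathsf A(\bar n)\ge D^{-2}\bar n_1^2$. So $\mathcal T$ is invertible by a Neumann series, and
$$\|\omega\mathcal T^{-1}\omega^{-1}-\mathsf A(\bar n)^{-1}\|_{L^2\to L^2}\lesssim h.\tag{10}$$
Define
$$Y=-D\,\mathcal T^{-1}(\Theta^*e_2),\qquad(\Psi,\Pi)=P\partial_\vartheta^{-1}Y,$$
$$V=n^\perp\partial_\vartheta\Psi+N^{-1}\nabla^\perp\Psi,\qquad U=v_D[\Theta^0].$$
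Then
$$|Y|_\omega+|V|_\omega+|n\Psi|_\omega+|U|_\omega+|U\cdot n|_\omega\lesssim|\Theta|_\omega.\tag{11}$$

We need one bound with a sharp constant. A direct computation gives
$$\big(-D\mathsf A(\bar n)^{-1}e_2\big)_1=\frac{D\bar n_1}{\bar n_1^2+D^4\bar n_2^2},\tag{12}$$
and this has modulus at most $(1+o(1))D$. By (10), $|Y_1|_\sigma\le(1+o(1))D|\Theta^*|_\sigma$. Moreover $|V+e_2PY_1|_\sigma\le o(1)|Y_1|_\sigma$.

By (5), $|U_1|_\sigma\le|\Theta^0|_\sigma$ and $|U_2|_\sigma\le D|\Theta^0|_\sigma$. The fields $U$ and $V$ are orthogonal componentwise, since $V$ has zero $\vartheta$-mean. As $\|\partial_2\bar f\|_{L^\infty}\le1+o(1)$, Lemma 3(c) yields
$$|(U+V)\cdot\nabla\bar f|_\sigma\le\big((1+o(1))D+C\big)|\Theta|_\sigma.\tag{13}$$

**Step 3. The profile system.** We solve
$$\partial_\tau\Theta+P\mathcal N_1=0,\qquad\partial_\tau\phi+P\mathcal N_2=0,\tag{14}$$
with $\Theta(0)=aP[\chi(y_1)\chi(y_2)\cos\vartheta]$ and $\phi(0)=0$, where
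$$\mathcal N_1=\bar v\cdot\nabla\Theta+(U+V)\cdot\nabla\bar f+(U+V)\cdot\nabla\Theta+(n\cdot\nabla^\perp\Psi)\,\partial_\vartheta\Theta,$$
$$\mathcal N_2=\bar v\cdot\nabla\phi+U\cdot n.$$
This is a locally Lipschitz ODE in the range of $P$, on the open set $|\nabla\phi|_h<2h^{10}$.

Let $\sigma=h(2-\Lambda\tau)$, with a constant $\Lambda$ chosen below. For large $k$ we have $\sigma\in[h,2h]$. Put
$$\mathcal E_\mu^2=|\Theta|_{\sigma,\mu}^2+h^{20}|\nabla\phi|_{\sigma,\mu}^2,$$
and assume as a bootstrap hypothesis that $\mathcal E_0\le h^{20}$. Since $(Nh)^{1-\gamma}\le h^{-1}$, the frequency cutoff gives
$$\mathcal E_{1/2}^2\le2h^{-1}\mathcal E_{\gamma/2}^2.$$

At a fixed time with $\mathcal E_0\ne0$, use the weight $\omega$ with $\nu=h\mathcal E_0/\mathcal E_{1/2}\le h$. Then $|\Theta|_\omega\le2\mathcal E_0$ and $|\nabla\phi|_\omega\le2h^{10}$. By (11), each $F\in\{U,V,n\Psi,U\cdot n\}$ satisfies
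$$|F|_\sigma\lesssim\mathcal E_0,\qquad|F|_{\sigma,1/2}\le\nu^{-1}|F|_\omega\lesssim h^{-1}\mathcal E_{1/2}.$$

Pair the first equation of (14) with $\Theta$, and the gradient of the second with $h^{20}\nabla\phi$. Apart from (13), the contributions are as follows.

- By Lemma 3(c), (d), the terms containing $\bar v$ contribute at most $Ch\mathcal E_{\gamma/2}^2+C\mathcal E_0^2$.
- Since $n$ is a gradient, $n\cdot\nabla^\perp\Psi=\nabla^\perp\cdot(n\Psi)$. By Lemma 3(b), the last two terms of $\mathcal N_1$ contribute $\lesssim h^{-7}\mathcal E_0\mathcal E_{1/2}^2\lesssim h^{12}\mathcal E_{\gamma/2}^2$.
- The term $U\cdot n$ contributes at most $h^{20}|U\cdot n|_{\sigma,1/2}|\nabla\phi|_{\sigma,1/2}\lesssim h^8\mathcal E_{\gamma/2}^2$.

Therefore
$$\tfrac12\tfrac d{d\tau}\mathcal E_0^2+\Lambda h(\mathcal E_{\gamma/2}^2-\mathcal E_0^2)\le\big((1+o(1))D+C\big)\mathcal E_0^2+Ch\mathcal E_{\gamma/2}^2,$$
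with $C$ independent of $\Lambda$. Take $\Lambda=C$. Since $I\le4\log N$, we have $e^{o(1)I}\lesssim1$, and so
$$\mathcal E_0(\tau)\lesssim ae^{I(\tau)}\le h^{21}.\tag{15}$$
This improves the bootstrap hypothesis. Hence (14) is solvable on $[0,\tau_1]$, and (15) holds there. By Lemma 3(a) and (11),
$$\|\nabla\phi\|_{L^\infty}\le Ch^7,\qquad\|(\Theta,U,V)\|_{W^{1,\infty}(\mathbb R^2\times\mathbb T)}\lesssim h^{16}.\tag{16}$$
Also (8) applies to $Y$, $\mathcal N_1$ and $\mathcal N_2$.

**Step 4. A lower bound.** Let $y(\tau)$ be the trajectory of $\bar v$ starting at $0$. It lies on the axis, and $|y(\tau)|=o(1)$. Let $\beta(\tau)$ be the coefficient of $e^{i\vartheta}$ in $\Theta(\tau,y(\tau),\cdot)$.

By Lemma 3(a), $\|Y\|_{L^\infty}\lesssim h^{-3}\mathcal E_0$ and $\|\nabla(\Psi,\Pi)\|_{L^\infty}\lesssim h^{-5}\mathcal E_0$. With (8), (15) and (16), we obtain pointwise
$$\mathsf A(\bar n)Y=-D\Theta^*e_2+O(h^3ae^I),\qquad V=\bar n^\perp Y_1+O(h^3ae^I).$$
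On the axis $\bar n_2=0$, so (12) gives $V=-D\Theta^*e_2+O(h^2ae^I)$ there.

The last two terms of $\mathcal N_1$ are pointwise $\lesssim h^{-10}\mathcal E_0^2\le h^{10}\mathcal E_0$. The term $U\cdot\nabla\bar f$ does not depend on $\vartheta$. Hence
$$\beta'=D\,\partial_2\bar f(\tau,y(\tau))\,\beta+O(h^2ae^I),\qquad\beta(0)=\big(\tfrac12+o(1)\big)a.$$
Put $J(\tau)=\int_0^\tau D\,\partial_2\bar f(\tau',y(\tau'))\,d\tau'$. By (9), $|J-I|=o(\log N)$. Thus $|e^{-J}\beta-\beta(0)|\lesssim h^2a$, and $|\beta|\ge N^{-o(1)}ae^I$. In particular,
$$|\beta(\tau)|\ge2h^{22}\qquad\text{if }I(\tau)\ge4\log N-1.\tag{17}$$

**Step 5. The exact solution.** Put $f_{\rm ap}=\bar f+\Theta^\sharp$ and $v_{\rm ap}=\bar v+U+V^\sharp$. The chain rule and Sobolev embedding in $\vartheta$ give $\|F^\sharp\|_{H^m}\le N^C\|F\|_{H^{m+1}}$ for $m\le4$. With (16),
$$\|f_{\rm ap}\|_{H^4}\le N^C,\qquad\|v_{\rm ap}\|_{L^\infty}\le C,\qquad\|\nabla f_{\rm ap}\|_{L^\infty}+\|\nabla v_{\rm ap}\|_{L^\infty}\le Nh^{15}.\tag{18}$$

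The field $V^\sharp=N^{-1}\nabla^\perp(\Psi^\sharp)$ is divergence free. The equation for $Y$ gives
$$V^\sharp+N^{-1}M^{-2}\nabla(\Pi^\sharp)=-D(\Theta^*)^\sharp e_2-\big(\mathsf A(n)(1-P)Y\big)^\sharp.$$
Apply the multiplier
$$\mathbb P_D=\mathrm{Id}-\frac{(M^{-2}\xi)\otimes\xi}{\xi\cdot M^{-2}\xi}.$$
It has norm $\lesssim1$, fixes divergence-free fields, annihilates fields of the form $M^{-2}\nabla F$, and satisfies $-D\mathbb P_D(Fe_2)=v_D[F]$. By (8), $v_D[f_{\rm ap}]+E-v_{\rm ap}$ is therefore negligible in $H^3$.

Since $NV\cdot n=n\cdot\nabla^\perp\Psi$, the chain rule and (14) give
$$\partial_\tau f_{\rm ap}+v_{\rm ap}\cdot\nabla f_{\rm ap}=\big((1-P)\mathcal N_1+N\partial_\vartheta\Theta\,(1-P)\mathcal N_2\big)^\sharp.$$
So $f_{\rm ap}$ solves (6) up to a residual $\mathcal R$ that is negligible in $L^2$.

Let $d=f-f_{\rm ap}$. Then $d(0)$ is negligible in $H^3$, and
$$\partial_\tau d+(v_D[f]+E)\cdot\nabla d+v_D[d]\cdot\nabla f_{\rm ap}=-\mathcal R.$$
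While $\|d\|_{H^3}\le N^{-1}$, (18) and the usual commutator estimate give
$$\tfrac d{d\tau}\|d\|_{L^2}\le Nh^{14}\|d\|_{L^2}+\|\mathcal R\|_{L^2},$$
$$\tfrac d{d\tau}\|f\|_{H^4}\le C\big(1+\|\nabla v_D[f]\|_{L^\infty}+D\|\nabla f\|_{L^\infty}\big)\|f\|_{H^4}\le Nh^{14}\|f\|_{H^4}.$$
A negligible quantity stays negligible after multiplication by $N^Ce^{Nh^{14}}$. Hence $\|d\|_{H^3}\le\|d\|_{L^2}^{1/4}\|d\|_{H^4}^{3/4}$ is negligible. By continuity, $f$ exists on $[0,\tau_1]$, $d$ is negligible in $H^3$ there, and the stated upper bounds hold.

**Step 6. The seminorm.** Suppose $I(\tau)\ge4\log N-1$. Let $Q$ be an axis-parallel square of side $10/N$ with centre $y_Q\in B(y(\tau),h^8)$. By (16) and (17), the first Fourier coefficient of $\Theta(\tau,y_Q,\cdot)$ has modulus at least $h^{22}$. So this function has oscillation at least $h^{22}$. On $Q$,
$$f(\tau,y)=\bar f(\tau,y_Q)+\Theta(\tau,y_Q,N\varphi(\tau,y))+O(1/N).$$
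Since $\partial_1\varphi=1+o(1)$, the phase $N\varphi$ covers a full period on the horizontal segment of length $8/N$ centred at $y_Q$. Also $\|\nabla f\|_{L^\infty}\le N$.

Thus $Q$ contains two discs of radius $h^{23}/N$ such that the values of $f$ on one exceed those on the other by at least $h^{23}$. Hence
$$[f]_{s,Q}\ge cN^{2+s}h^{23}(h^{23}/N)^4=cN^{s-2}h^{115}.$$
There are at least $cN^2h^{16}$ disjoint such squares, all in $B_1$. So $[f]_{s,B_1}\ge cN^sh^{131}\ge N^{s/2}$. ∎

## 4. A layer that keeps straining while it is flattened

Away from the support of $\rho$, we have $u[\rho]=\nabla\partial_2(\frac1{2\pi}\log|\cdot|)*\rho$. Suppose $\rho(z+\ell My)=\eta\ell f(y)$, where $f$ has compact support not containing $0$. Then $\partial_1u_1[\rho](z)=\eta\,\mathcal S(D,f)$, where
$$\mathcal S(D,f)=\int\mathcal K(My)f(y)\,dy,\qquad\mathcal K(x)=\frac{x_2(x_2^2-3x_1^2)}{\pi|x|^6}.$$
Given $R$, put
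$$\Omega_m=\{y:\ (mR)^{-1}\le|y_1|\le mR,\ \ (mR)^{-1}\le y_2\le mR\}.$$

**Lemma 7.** *There are absolute constants $0<c_1<c_2$ with the following property. For every $W\ge1$ there are $R\ge6$, $\varepsilon_W>0$ and an even Gevrey $G\le0$ supported in $\Omega_1$, such that every $f\le0$ supported in $\Omega_2$ with $\|f-G\|_{L^\infty}\le\varepsilon_W$ satisfies*
$$0\le\mathcal S(D,f)\le c_2\quad\text{for }D\ge\tfrac12,\qquad\mathcal S(D,f)\ge c_1\quad\text{for }\tfrac12\le D\le e^W.$$

*Proof.* Let $\Gamma(\lambda)=\lambda^{3/2}(3-\lambda^2)(1+\lambda^2)^{-3}$. In terms of the Beta function,
$$\int_0^\infty\Gamma=\tfrac32\mathrm B(\tfrac54,\tfrac74)-\tfrac12\mathrm B(\tfrac94,\tfrac34)=\tfrac23\mathrm B(\tfrac54,\tfrac74)>0.$$
Fix $\lambda_0\in(0,\frac14)$ with $2c_1:=\int_{4\lambda_0}^\infty\Gamma>0$, and put $c_2=2\int_0^\infty|\Gamma|$.

Choose a Gevrey $H:(0,\infty)\to[0,1]$ that equals $1$ on $[\lambda_0,2e^{2W}]$ and is nonincreasing on $[\lambda_0,\infty)$. Choose a Gevrey $A\ge0$ supported in $[1,2]$ with $\int A(b)b^{-3/2}db=\pi$. Set
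$$G(y)=-A(|y_1|y_2)\,H(y_2/|y_1|)$$
for $y_2>0$, $y_1\neq0$, and $G=0$ elsewhere. Choose $R\ge6$ with $\operatorname{supp}G\subset\Omega_1$.

Put $x=My$. In the first quadrant use the coordinates $b=x_1x_2$ and $\lambda=x_2/x_1$, for which $dx=db\,d\lambda/(2\lambda)$. This gives
$$\mathcal S(D,G)=\int_0^\infty H(D^2\lambda)\,\Gamma(\lambda)\,d\lambda\le c_2/2.$$
The function $\Gamma$ is positive on $(0,\sqrt3)$ and negative beyond. For $D\ge1/2$, the function $H(D^2\lambda)$ is nonincreasing on $[4\lambda_0,\infty)$. Therefore
$$\mathcal S(D,G)\ge2c_1H(\sqrt3D^2),$$
and the right side equals $2c_1$ for $D\le e^W$. If $H(\sqrt3D^2)=0$, the integrand is nonnegative and not identically zero. So $\mathcal S(D,G)>0$ for all $D\ge1/2$.

On $\Omega_2$ we have $|My|\ge1/(4R)$. Hence $|\mathcal S(D,f)-\mathcal S(D,G)|\le C_R\varepsilon_W$, uniformly in $D$. For small $\varepsilon_W$ this gives the bounds by $c_1$ and $c_2$, and positivity on the compact range $\frac12\le D\le2R$. For $D\ge2R$ we have $\mathcal K(My)\le0$ on $\Omega_2$, so $\mathcal S(D,f)\ge0$. ∎

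## 5. Proof of Theorem 2

We may assume $q\le2$, so that the $B^3_{1,q}$ norm controls the $H^2$ norm.

Suppose the functions $F_j$ are bounded in $C^4$ and supported in a fixed ball, and $\ell_{j+1}\le\ell_j/2\le1/2$. Then
$$\Big\|\sum_{j=1}^k\ell_jF_j(\cdot/\ell_j)\Big\|_{B^3_{1,q}}\le Ck^{1/q}.\tag{19}$$
Indeed, the Littlewood–Paley pieces satisfy
$$2^{3m}\|\Delta_m(\ell_jF_j(\cdot/\ell_j))\|_{L^1}\le C\min\big((2^m\ell_j)^3,(2^m\ell_j)^{-1}\big).$$
After summing in $j$, we get a sequence in $m$ with supremum at most $C$ and sum at most $Ck$.

**Step 1. The hole.** This step follows [1, Lemma 2.1]. Fix a radial cutoff $\chi_0\in C_c^\infty$ equal to $1$ near $0$. By evenness, $\nabla(\bar\rho+\theta_*)(0)=\lambda e_2$ for some $\lambda$. Add to $\theta_*$ the function
$$-\frac\lambda m\sum_{j=m+1}^{2m}x_2\,\chi_0(2^jx).$$
Its $C^1$ norm is at most $C|\lambda|$. By (19), its $B^3_{1,q}$ norm tends to $0$ as $m\to\infty$. The resulting total density $\rho_*$ has $\nabla\rho_*(0)=0$.

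Next add $-\chi_0(x/r')(\rho_*-\rho_*(0))$. This equals $r'^2F(x/r')$ with $F$ bounded in $C^4$ as $r'\to0$. So it is $O(r')$ in $C^1\cap B^3_{1,q}$.

Both corrections are even and have arbitrarily small support. Subtracting a constant from $\bar\rho$, we may now assume that
$$\bar\rho+\theta_*=0\text{ on }B_{4r},\qquad4r<\varepsilon.$$
It remains to find a perturbation that is arbitrarily small in $C^1\cap B^3_{1,q}$ and produces the inflation.

**Step 2. The data.** Put $\kappa=\frac12(1-\frac1q)\le\frac14$ and $W=24c_2/(c_1\kappa)$. Take $G$ and $R$ from Lemma 7. From now on, constants may depend on all these choices, but not on $k$ or $j$. Set
$$\eta=k^{\kappa-1},\qquad\ell_j=e^{-jk},\qquad T_k=2k^{-\kappa/2},$$
and
$$\psi=\eta\sum_{j=1}^{k+1}\ell_jf_j^{\rm in}(x/\ell_j),\qquad f_j^{\rm in}=G\ \ (j\le k),\qquad f^{\rm in}_{k+1}=g_N.$$
For large $k$ the summands have disjoint supports in $B_r$. Thus $\|\psi\|_{C^1}\le C\eta$, and (19) gives $\|\psi\|_{B^3_{1,q}}\le Ck^{-\kappa}$. Together with Step 1, this proves the smallness claim and (3).

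Let $\theta$ be the maximal smooth solution with datum $\theta_*+\psi$. It is even. Transport $\bar\rho+\theta_*$ and each summand of $\psi$ by its velocity. This gives
$$\bar\rho+\theta=\rho_0+\rho_1+\dots+\rho_{k+1}.$$
Put $u^0=u[\rho_0-\bar\rho]$, and $u^j=u[\rho_j]$ for $j\ge1$. Define the centre $z(t)$ by
$$\dot z=\sum_{j=0}^ku^j(t,z),\qquad z(0)=0.$$
By symmetry $z_1=0$, and $\nabla u^j(t,z)=\operatorname{diag}(b_j,-b_j)$ for some $b_j(t)$.

For $1\le j\le k+1$, define $D_j$, $M_j$ and $f_j$ by
$$D_j(t)=\exp\int_0^t\sum_{i=0}^{j-1}b_i,\qquad M_j=\operatorname{diag}(D_j,D_j^{-1}),\qquad\rho_j(t,z+\ell_jM_jy)=\eta\ell_jf_j(\eta t,y).$$
Then $f_j$ solves (6) in the time $\tau=\eta t$, with $D=D_j$ and $E=E_j$. Here, for $x=z+\ell_jM_jy$,
$$E_j=\frac{M_j^{-1}}{\eta\ell_j}\Big[\sum_{i<j}\big(u^i(x)-u^i(z)-\nabla u^i(z)(x-z)\big)+\sum_{i>j}u^i(x)-\sum_{j\le i\le k}u^i(z)\Big].\tag{20}$$

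Let $\Omega^j_m=\Omega_m$ for $j\le k$, and $\Omega_m^{k+1}=[-mR,mR]^2$. Consider any interval $[0,t_0]$ of smooth existence with
$$t_0\le T_k,\qquad\mathcal I(t_0):=\eta\int_0^{t_0}D_{k+1}\,dt\le4k^3,\tag{21}$$
on which the following bootstrap hypotheses hold.

- **(H1)** $\rho_0=0$ on $B_{2r}$, $\ \|\rho_0-\bar\rho\|_{H^3}\le\|\theta_*\|_{H^3}+1$, and $|z|\le r/4$.
- **(H2)** $\frac12\le D_j\le e^{k/10}$ for all $j$.
- **(H3)** $\operatorname{supp}f_j\subset\Omega_2^j$ for all $j$.

They hold for small times. We improve each of them for large $k$.

**Step 3. Interaction between the layers.** For $i\ge1$ we have $\|\rho_i\|_{L^1}\le C\eta\ell_i^3$ and $\operatorname{supp}\rho_i\subset B(z,C\ell_iD_i)\subset B_{r/2}$. For $1\le i\le k$, the support also lies in $\{|x_1|\ge\ell_iD_i/(2R)\}$.

Off this support, $u^i$ is harmonic, and
$$|u^i(x)|\le C\eta\ell_i^3\operatorname{dist}(x,\operatorname{supp}\rho_i)^{-2}.$$
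The field $u^0$ is bounded by (H1). It is harmonic in $B_{2r}$, where its divergence and curl vanish.

Fix $j$, and consider a disc of radius $\ell_jD_j/(8R)$ centred at a point of $z+\ell_jM_j\Omega_3^j$. All terms in the bracket of (20) are harmonic on this disc, and they obey the following bounds.

- The Taylor remainder is at most $C\ell_j^2D_j^2$ for $i=0$, and at most $C\eta\ell_j^2D_j^2/\ell_i$ for $1\le i<j$.
- For $i>j$, $|u^i(x)|\le C\eta\ell_i^3/\ell_j^2$.
- For $j\le i\le k$, $|u^i(z)|\le C\eta\ell_iD_i^{-2}$.

Since $\|M_j^{\pm1}\|\le4D_j$, the right side of (20) is bounded on the disc by
$$Ck\eta^{-1}D_j^3e^{-k}+CD_j^{-1}\le C.$$
Interior estimates for harmonic functions now give $|\partial_y^\alpha E_j|\le C^{|\alpha|+1}\alpha!$ on $\Omega_3^j$.

Each component of $\Omega_3^j$ is a rectangle. On it, $E_j$ has a stream function vanishing at the centre. Multiply this stream function by a fixed even Gevrey cutoff, supported in the interior of $\Omega^j_3$ and equal to $1$ near $\Omega^j_2$, and take $\nabla^\perp$. The resulting field satisfies (7), with $C_0$ independent of $j$ and $k$. For $j=k+1$ it has the symmetry required in Proposition 6. By (H3), $f_j$ solves (6) with this field in place of $E_j$.

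We have $\eta T_k\le k^{-1/2}$. So Lemma 5 applies to $f_1,\dots,f_k$, and Proposition 6 applies to $f_{k+1}$. All these functions are transported by bounded velocities. Their supports therefore move by $o(1)$, which improves (H3).

For $j\le k$ we also have $f_j\le0$ and $\|f_j-G\|_{L^\infty}=o(1)$. Lemma 7 gives
$$0\le b_j\le c_2\eta,\qquad b_j\ge c_1\eta\ \text{ whenever }D_j\le e^W\qquad(1\le j\le k).\tag{22}$$

**Step 4. Closing the bootstrap.** By (H1), $|b_0|\le C$. Hence
$$-Ct\le\log D_j(t)\le Ct+c_2\eta jt\le Ck^{\kappa/2},\tag{23}$$
which improves (H2).

Since $\rho_0$ vanishes on $B_{2r}$, it is also transported by $u^0+u'$, where
$$u'=(1-\chi(|x|/r))\sum_{j\ge1}u^j.$$
The far-field bounds give $\|u'\|_{H^4}\le C$. The standard energy estimate then yields
$$\tfrac d{dt}\|\rho_0-\bar\rho\|_{H^3}\le C(1+\|\rho_0-\bar\rho\|_{H^3})^2.$$
Also $\|u^0+u'\|_{L^\infty}+|\dot z|\le C$. Since $T_k\to0$, this improves (H1).

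Finally, (H1), (H2), Lemma 5 and Proposition 6 bound $\|\theta\|_{H^3}$ by a constant independent of $t_0$. So the solution stays smooth, and (H1)–(H3) hold, up to and including the first time $T$ at which one of the inequalities in (21) becomes an equality.

**Step 5. The flattening is large enough.** Put $t_j=W/(2c_2\eta j)$ for $1\le j\le k$. By (22) and (23), $b_j(t)\ge c_1\eta$ for $t\le\min(t_j,T)$. We have $t_j\le T_k/2$ when $j\ge j_0:=Wk^{1-\kappa/2}/(2c_2)$. Therefore, for $T_k/2\le t\le T$,
$$\log D_{k+1}(t)\ge-1+\frac{c_1W}{2c_2}\sum_{j_0\le j\le k}\frac1j\ge\frac{c_1W\kappa}{4c_2}\log k-C=6\log k-C.$$
If $T=T_k$, this gives $\mathcal I(T)\ge ck^5$, contradicting (21). Hence $T<T_k$ and $\mathcal I(T)=4k^3=4\log N$.

**Step 6. Conclusion.** By (H2), the inequality $\mathcal I(t)\ge4\log N-1$ holds on a subinterval of $[0,T]$ of length at least $e^{-k/10}$. On the set $z+\ell_{k+1}M_{k+1}B_1\subset B_r$ we have $\bar\rho+\theta=\rho_{k+1}$. At those times, Proposition 6 and a change of variables give
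$$[\bar\rho+\theta]_{s,B_r}\ge\eta\,\ell_{k+1}^{3-s}(4D_{k+1})^{-2-s}N^{s/2}\ge e^{sk^3/2-Ck^2}.$$
Since $[\bar\rho]_{s,B_r}$ is finite, $\int_0^T[\theta]_{s,B_r}\,dt\to\infty$ as $k\to\infty$, while $T\to0$. ∎

## 6. Proof of Theorem 1

### The classes (A1)–(A3) are admissible

Let $\theta$ be as in (A1), let $\tilde\theta$ be a smooth solution, and put $d=\theta-\tilde\theta$. Add the energy inequality for $\theta$ and the energy equality for $\tilde\theta$. Subtract twice the weak formulation for $\theta$ tested with $\tilde\theta$. The result is
$$\|d(t)\|_{L^2}^2\le\|d(0)\|_{L^2}^2-2\int_0^t\!\!\int d\;u[d]\cdot\nabla(\bar\rho+\tilde\theta).$$
Since $\|u[d]\|_{L^2}\le\|d\|_{L^2}$, Grönwall's lemma gives (2).

For (A2), we may assume $s<1$, and we use the argument of [20]. Both $\theta$ and $u$ lie in $L^3_tH^s\subset L^3_tB^{s-1/3}_{3,\infty}$. After mollification at scale $\ell$, the energy flux is bounded by
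$$\|(u\theta)_\ell-u_\ell\theta_\ell\|_{L^{3/2}}\|\nabla\theta_\ell\|_{L^3}\le C\ell^{3s-2}\|\theta\|_{H^s}^3.$$
Its time integral tends to zero with $\ell$. So the energy equality holds, and we are in case (A1).

For (A3), add $\nu\Delta\theta$ to the right side of (1) and take global Leray-type solutions. The computation for (A1) acquires one more term, at most $\nu\int_0^t\|\nabla\tilde\theta\|_{L^2}^2$. Letting $\nu\to0$ gives (2), by weak lower semicontinuity.

### An openness property

By (2) and Fatou's lemma, the following holds.

**(O)** Suppose a smooth solution on $[0,T']$ satisfies $\int_0^{T'}[\tilde\theta]_{s,B}\,dt>L$ for a ball $B$. Then the same inequality holds for every admissible solution on $[0,T']$ whose datum is close enough to $\tilde\theta(0)$ in $L^2$.

Indeed, a sequence of counterexamples would converge to $\tilde\theta$ in $L^\infty_tL^2$. A subsequence would converge almost everywhere, contradicting Fatou's lemma.

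### Proof of (a)

Assume $\varepsilon<1$ and start from $\theta^{(0)}=0$. At step $m\ge1$, apply Theorem 2 to $\theta_*=\theta^{(m-1)}$ with parameters
$$s_m=\frac1{m+1},\qquad q,\qquad\varepsilon_m=2^{-m-1}\min(\varepsilon,d_1,\dots,d_{m-1}).$$
This gives a datum $\theta^{(m)}=\theta^{(m-1)}+\psi_m$. Let $d_m>0$ be the $L^2$ radius that (O) provides for its solution, with $L=1/\varepsilon_m$.

Put $\theta_{\rm in}=\sum_m\psi_m$. The series converges in $H^2\cap B^3_{1,q}$, and the sum of the two norms is less than $\varepsilon$. By (3), $\|\psi_m\|_{C^1}\le C\varepsilon_{m-1}+\varepsilon_m$ for $m\ge2$, so the series also converges in $C^1$. It is locally finite away from $0$, so $\theta_{\rm in}$ is smooth there.

For every $m$ we have $\|\theta_{\rm in}-\theta^{(m)}\|_{L^2}<d_m$. Let $\theta$ be an admissible solution on $[0,T]$, and fix $s$ and $r$. For all large $m$, (O) gives
$$\int_0^T[\theta]_{s,B_r}\,dt\ge\int_0^{\varepsilon_m}[\theta]_{s_m,B_{\varepsilon_m}}\,dt>\frac1{\varepsilon_m}.$$
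So the left side is infinite. The last assertion of (a) follows from (A2).

### Proof of (b)

For $m\ge2$, consider the set of data all of whose admissible solutions on $[0,1/m]$ satisfy
$$\sup_{x_0}\int_0^{1/m}[\theta]_{1/m,\,B(x_0,1/m)}\,dt>m.$$
Let $O_m$ be its interior in $H^2$. We claim that $O_m$ is dense.

Take any $\theta_*\in C_c^\infty$, and let $\theta^a$ be its smooth solution on some interval $[0,T_*]$. Let $\theta^b$ be the solution on $[0,T]$ given by Theorem 2 with zero base datum, $s=1/m$ and $\varepsilon<\min(T_*,1/m)$.

Equation (1) is invariant under horizontal translations. The sum $\theta^a+\theta^b(\cdot-Le_1)$ is bounded in $C([0,T];H^4)$ uniformly in $L$. It solves (1) up to two cross terms, which tend to $0$ in $C([0,T];H^3)$ as $L\to\infty$. By the $H^3$ energy estimate for the difference, the exact solution with the same datum exists on $[0,T]$ for large $L$, and differs from this sum by $o(1)$ in $H^3$.

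Translated back by $Le_1$, these exact solutions converge to $\theta^b$ in $C([0,T];L^2_{\rm loc})$. By Fatou's lemma and (O), the datum $\theta_*+\theta^b(0,\cdot-Le_1)$ lies in $O_m$ for large $L$. It is within $\varepsilon$ of $\theta_*$ in $H^2$, which proves the claim.

By Baire's theorem, $\bigcap_mO_m$ is a dense $G_\delta$ set. For data in it, every admissible solution satisfies
$$\sup_{x_0}\int_0^T[\theta]_{s,B(x_0,1)}\,dt=\infty\qquad\text{for all }T>0,\ s\in(0,1).$$
This excludes $L^1(0,T;W^{s',p})$ for every $s'>0$ and $1\le p\le\infty$. ∎
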